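\documentclass[a4paper,12pt,leqno]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{(1)}
\setlist{nosep}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{notation}[subsection]{Notation}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
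\newcommand{\Qlb}{\overline{\Q_\ell}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Img}{\mathrm{Im}}
\newcommand{\Cl}{\mathrm{Cl}}
\numberwithin{equation}{section}

\begin{document}

\title{Compatible systems in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for any family of varieties of finite type over $\Z$, the
characteristic polynomial of Frobenius on each compactly supported
$\ell$-adic cohomology group of the fibers has integer coefficients and is
independent of $\ell$, outside finitely many characteristics. No smoothness
or properness is assumed. We deduce a similar statement over local fields.
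We also prove that, for every motive over a number field in the sense of
Andr\'e, the Frobenius classes in the motivic Galois group are rational and
independent of $\ell$ at almost all places, as conjectured by Serre. The
proofs compare different primes $\ell$ through the discriminants of
vanishing cohomology.
\end{abstract}

\section{Introduction}\label{s.1}

Let $X$ be a separated scheme of finite type over a finite field $\F_q$ of
characteristic~$p$, and let $\Fr$ be the geometric Frobenius. It is a
classical conjecture that for each $i$ the polynomial
\begin{equation}\label{e.P}
\det(1-T\Fr,H^i_c(X_{\overline{\F_q}},\Q_\ell))
\end{equation}
has integer coefficients and does not depend on the prime $\ell\neq p$ (see
\cite{Katz}, \cite{Illusie}). The alternating product of these polynomials
is independent of $\ell$ by the trace formula. If $X$ is proper and smooth,
then the factors are separated by their weights and the conjecture is a
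theorem of Deligne \cite{WeilI}, \cite{WeilII}. In general the same
eigenvalue can occur in consecutive degrees, and the zeta function does not
determine \eqref{e.P}.

This paper proves the conjecture when $p$ is large with respect to the
complexity of $X$.

\begin{defn}\label{d.comp}
Let $B$ be a scheme of finite type over $\Z$ and, for each prime $\ell$, let
$\cF_\ell$ be a constructible $\Q_\ell$-sheaf on $B[1/\ell]$. The system
$(\cF_\ell)_\ell$ is \emph{compatible} if for every finite field $\F_q$ and
every $b\in B(\F_q)$, the polynomial $\det(1-T\Fr,(\cF_\ell)_{\bar b})$
belongs to $\Q[T]$ and is the same for all $\ell\nmid q$.
\end{defn}

\begin{theorem}\label{t.main}
Let $f\colon X\to B$ be a separated morphism of schemes of finite type over
$\Z$. There exists an integer $N\ge 1$ such that for every $i$, the system
$(R^if_!\Q_\ell)_\ell$ is compatible on $B[1/N]$, with Frobenius polynomials
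in $\Z[T]$.
\end{theorem}

To our knowledge this was open even for $B=\Spec(\Z)$, where it says that
each compactly supported cohomology group of an arbitrary variety over $\Q$
gives a compatible system of Galois representations. For the universal
family of locally closed subschemes of given degree, the theorem reads as
follows.

\begin{cor}\label{c.deg}
For all $n,d\ge 1$ there exists $p_0$ with the following property. Let $\F_q$
be a finite field of characteristic $p>p_0$ and let $X=Y-Z$, where
$Y,Z\subseteq \bP^n_{\F_q}$ are defined by equations of degree at most $d$.
Then for every $i$, the polynomial \eqref{e.P} belongs to $\Z[T]$ and is
independent of $\ell\neq p$.
\end{cor}

Lu and Zheng \cite{LZ} proved that compatible systems remain compatible
along the boundary in a suitable sense, and deduced Serre's conjectures
\cite[Section 2.3]{Serre70} on the Weil group action for proper smooth
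varieties in equal characteristic. Together with their results, Theorem
\ref{t.main} gives a statement for arbitrary varieties, in mixed as well as
in equal characteristic.

\begin{cor}\label{c.local}
Let $f\colon X\to B$ be as in Theorem \ref{t.main}. There exists $N\ge 1$
such that for every local field $K$ of residue characteristic $p\nmid N$,
every $b\in B(K)$, every $\sigma$ in the Weil group of $K$, and every $i$,
$\tr(\sigma,H^i_c(X_{\bar b},\Q_\ell))$ is a rational number independent of
$\ell\neq p$.
\end{cor}

The method applies to every piece of cohomology cut out by a motivated
correspondence. Let $E\subseteq \C$ be a number field and let $M$ be a motive
over $E$ in the sense of Andr\'e \cite{Andre}. Its motivic Galois group $G$
is a reductive group over $\Q$, not necessarily connected, and the
$\ell$-adic realization of $M$ defines $\rho_\ell\colon \Gal(\bar E/E)\to
G(\Q_\ell)$. Let $\Cl(G)=\Spec(\Q[G]^G)$ be the variety of conjugacy classes.

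\begin{theorem}\label{t.mot}
For all but finitely many finite places $v$ of $E$, there exists $c_v\in
\Cl(G)(\Q)$ such that for every prime $\ell$ not divisible by $v$,
$\rho_\ell$ is unramified at $v$ and the class of $\rho_\ell(\Fr_v)$ is
$c_v$. In particular, the $\ell$-adic realizations of $M$ form a compatible
system.
\end{theorem}

\begin{remark}\label{r.hist}\leavevmode
\begin{enumerate}
\item In Theorem \ref{t.main}, the equality of the \emph{Betti numbers} for
    large $p$ is classical. It follows from comparison with characteristic
    zero (see \cite{KL}). For the Frobenius polynomials, the parts of the
    cohomology governed by $1$-motives were treated by Ramachandran
    \cite{Ram}.
\item Theorem \ref{t.mot} is the rationality conjecture of Serre
    \cite[Section 12]{Serre94} at almost all places, formulated in Andr\'e's
    category. For abelian varieties, after earlier work of Noot \cite{Noot},
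    it is due to Kisin \cite{Kisin} and to Kisin and Zhou \cite{KZ}, who
    also control the exceptional places. See Laskar \cite{Laskar} and
    Commelin \cite{Commelin} for abelian motives.
\item For a fixed $p$, the conjecture on \eqref{e.P} remains open, as do
    Serre's conjectures over $p$-adic fields. By van Dobben de Bruyn
    \cite{vDdB}, the former would imply that homological equivalence is
    independent of $\ell$. We do obtain it without restriction on $p$ for
    varieties that lift to characteristic zero together with a normal
    crossing compactification (Corollary \ref{c.lift}). We say nothing about
    $\ell=p$.
\end{enumerate}
\end{remark}

The main ingredient is the following result in characteristic $p$, which is
valid for every $p$. Densities are natural densities.

\begin{theorem}\label{t.key}
Let $z$ be an algebraic cycle on a smooth projective variety $Y$ over
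$\overline{\F_p}$. Assume that the $\ell$-adic class of $z$ vanishes for a
set of primes $\ell$ of positive upper density. Then, for \emph{every}
$\ell\neq p$, the $\ell$-adic class of $z$ is orthogonal to all motivated
classes on $Y$.
\end{theorem}

Orthogonality to algebraic classes is obvious, since their intersection
numbers are rational. The point is to handle numbers of the form $\langle
z,L^{-1}z'\rangle$, where $L$ is a Lefschetz operator. We make them appear in
the discriminant of the vanishing cohomology of a hypersurface containing
given subvarieties. Modulo squares, such a discriminant is a value of a
Frobenius polynomial, hence comes from a single rational number for all
$\ell$. A rational number that is a square at many primes is then severely
constrained at the other primes.

Relations between discriminants and values of Frobenius polynomials go back
to the Artin--Tate formula \cite{Tate}, and were studied modulo squares by
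Abdurrahman and Venkatesh \cite{AV}. Quadratic forms at all primes were
used to study algebraic cycles by Ancona \cite{Ancona}. The monodromy of
hypersurfaces containing a subvariety was studied over $\C$ by Otwinowska and
Saito \cite{OS}.

Theorem \ref{t.key} is proved in Section \ref{s.2}. In Section \ref{s.3} we
apply it to exterior powers of correspondences and obtain the independence of
$\ell$ of certain traces (Theorem \ref{t.trace}). In Section \ref{s.4} we
check the hypotheses of that theorem by Hodge theory and prove the remaining
results.

\section{Homological equivalence and motivated classes}\label{s.2}

In this section and the next, $k$ is an algebraic closure of $\F_p$ and
$\ell$ runs through the primes different from $p$. Varieties are smooth and
projective over $k$, cycles have rational coefficients, and $H^*(Y)$ stands
for $H^*(Y,\Q_\ell)$. Tate twists are omitted when they are clear. For $Y$ of
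dimension $n$ with an ample class $L$, the map $L^s\colon H^{n-s}(Y)\to
H^{n+s}(Y)$ is bijective \cite[Th\'eor\`eme 4.1.1]{WeilII}. We call it a
\emph{Lefschetz isomorphism}. The Lefschetz involution $*$ is $L^s$ on
$H^{n-s}(Y)$ and its inverse on $H^{n+s}(Y)$.

A \emph{motivated class} on $Y$ is a linear combination of classes
$\pr_{Y*}(a\cup *b)$, where $a$ and $b$ are algebraic classes on a polarized
product $Y\times Y'$. We will use the following facts \cite[Propositions 2.1,
2.2]{Andre}, for one $\ell$ at a time: motivated correspondences are stable
under composition and tensor product, and they include the algebraic
correspondences and the inverses of the Lefschetz isomorphisms.

\begin{notation}\label{n.G}
Let $\cG\subseteq \prod_{\ell\neq p}\Q_\ell^\times$ be the subgroup generated
by $\Q^\times$ and the squares. Thus $(u_\ell)_\ell\in \cG$ if and only if
there exists $a\in \Q^\times$ such that $u_\ell/a$ is a square in $\Q_\ell$
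for every $\ell\neq p$. For a nondegenerate symmetric bilinear space $V$ over
$\Q_\ell$, we let $\disc(V)\in \Q_\ell^\times/\Q_\ell^{\times 2}$ denote the
determinant of a Gram matrix.
\end{notation}

Recall that the spinor norm $\theta\colon O(V)\to
\Q_\ell^\times/\Q_\ell^{\times 2}$ is the homomorphism sending the reflection
$s_x$ in a vector $x$ to $(x,x)/2$. Zassenhaus's formula \cite{Zas} states
that $\theta(h)=\det((1+h)/2)$ whenever this determinant is nonzero. In
particular, $\theta$ is locally constant. We have $\theta(-1)=2^{-\dim
V}\disc(V)$. Taking $h=-g$, we get
\begin{equation}\label{e.spin}
\disc(V)=\theta(g)\det(1-g)\quad\text{for all $g\in O(V)$ with
$\det(1-g)\neq 0$.}
\end{equation}

Let $Y$ be a connected variety of dimension $2j+1$, $j\ge 1$, embedded in a
projective space. For a smooth hyperplane section $D$, let $V_\ell(D)$ be the
orthogonal complement of $H^{2j}(Y)(j)$ in $H^{2j}(D)(j)$. By hard Lefschetz,
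\[H^{2j}(D)(j)=H^{2j}(Y)(j)\oplus V_\ell(D)\]
and the cup product is nondegenerate on $V_\ell(D)$. The smooth hyperplane
sections form a connected family, so that $\disc(V_\ell(D))$ does not depend
on $D$.

A \emph{Lefschetz pencil} is a pencil of hyperplane sections whose axis is
transversal to $Y$, whose general member is smooth, and whose other members
have exactly one singular point, which is ordinary quadratic. We need two
properties of such a pencil, valid also for $p=2$ (\cite[XV, XVIII]{SGA7},
\cite[Sections 4.2, 4.3]{WeilII}).
\begin{itemize}
\item The inertia group at a singular member acts on $H^{2j}(D)(j)$ either
    trivially or through the group of order two generated by a reflection
    $s_\delta$ with $(\delta,\delta)=(-1)^j2$.
\item The invariants of the geometric monodromy group are $H^{2j}(Y)(j)$.
\end{itemize}

\begin{prop}\label{p.disc}
If $Y$ admits a Lefschetz pencil, then $(\disc\, V_\ell(D))_\ell\in \cG$.
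\end{prop}

\begin{proof}
The dimension of $V_\ell(D)$ is independent of $\ell$, so we may multiply the
form by $(-1)^j$. Choose a finite field $\F_q$ over which the pencil is
defined, and let $U\subseteq \bP^1_{\F_q}$ be the locus of smooth members.
Then $\pi_1(U)$ acts on $V_\ell=V_\ell(D)$ by isometries. As $\bP^1_k$ is
simply connected, the image $\Gamma_\ell$ of $\pi_1(U_k)$ is topologically
generated by reflections $s_\delta$ with $\delta\in V_\ell$ and
$(\delta,\delta)=2$. Hence $\theta$ is trivial on $\Gamma_\ell$. It follows
that $\theta$ induces a character of $\Gal(k/\F_q)$ of order at most two, and
is trivial on $\pi_1(U_{\F_{q^2}})$.

Fix one prime $\ell_1$. Since $\Gamma_{\ell_1}$ has no nonzero invariants in
$V_{\ell_1}$, the vectors $\delta$ span $V_{\ell_1}$. Choose a basis
$\delta_1,\dots,\delta_r$ among them and put $c=s_{\delta_1}\cdots
s_{\delta_r}$. If $cx=x$, then $s_{\delta_1}x=s_{\delta_2}\cdots
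s_{\delta_r}x$, so that $(x,\delta_1)\delta_1$ lies in the span of
$\delta_2,\dots,\delta_r$. Thus $(x,\delta_1)=0$. Continuing, we find
$(x,\delta_i)=0$ for all $i$, so that $x=0$. Therefore $\det(1-c)\neq 0$.

By Chebotarev's theorem there is a closed point $t$ of $U_{\F_{q^2}}$ such
that $a=\det(1-\Fr_t,V_{\ell_1})$ is nonzero. By \cite{WeilI}, applied to $Y$
and to the fiber at $t$, the number $a$ is rational and equals
$\det(1-\Fr_t,V_\ell)$ for all $\ell$. Since $\theta(\Fr_t)=1$,
\eqref{e.spin} gives $\disc(V_\ell)=a$ for all $\ell$.
\end{proof}

Until the proof of Theorem \ref{t.key}, we fix a connected variety $Y$ of
dimension $2j+1$, $j\ge 1$, and a very ample line bundle $L$ on $Y$.

\begin{lemma}\label{l.pencil}
Let $Z\subseteq Y$ be smooth, closed, and purely of dimension $j$ (possibly
empty). Let $\tilde Y$ be the blowup of $Y$ along $Z$, with exceptional
divisor $E$. The following hold for all sufficiently large $d$.
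\begin{enumerate}
\item There is a smooth divisor $D\in \lvert dL\rvert$ containing $Z$.
\item The divisor $dL-E$ is very ample on $\tilde Y$ and the associated
    embedding admits a Lefschetz pencil.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For large $d$, the sections of $\mathcal{I}_Z\otimes L^d$ generate
$N_{Z/Y}^\vee\otimes L^d$, which has rank $j+1>\dim Z$. Thus the divisor of a
general section is smooth along $Z$. It is smooth elsewhere by Bertini's
theorem, as $dL-E$ is very ample for large $d$.

(2) Take $d$ such that $(d-3)L-E$ is very ample. Then the sections of $dL-E$
generate the $2$-jets at any point outside $E$, and the $1$-jets at any two
distinct points outside $E$ simultaneously. Let $e=\dim\lvert dL-E\rvert$. The
pairs $(y,H)$, where $H\in \lvert dL-E\rvert$ is singular at $y$, form an
irreducible variety of dimension $e-1$. Those for which $y\notin E$ and the
singularity is ordinary quadratic form a nonempty open subset. The remaining
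pairs thus give a set of divisors of dimension at most $e-2$. The divisors
singular at two points outside $E$ form a set of dimension at most
$2(2j+1)+e-2(2j+2)=e-2$. A general pencil avoids both sets, and its axis is
transversal by Bertini's theorem.
\end{proof}

For cycles $z$ and $z'$ of dimension $j$ on $Y$, we put
\[\beta(z,z')=(\langle z,L^{-1}z'\rangle)_\ell\in \prod_{\ell\neq p}\Q_\ell,\]
where $L^{-1}$ is the inverse of $L\colon H^{2j}(Y)(j)\to H^{2j+2}(Y)(j+1)$.
This pairing is bilinear and symmetric. For $Z\subseteq Y$ smooth and
connected of dimension $j$, we put
\[\nu_Z(d)=\int_Z \frac{c(N_{Z/Y})}{1+dL}.\]
This is a polynomial in $d$ with integer coefficients. It is nonzero, since
its leading coefficient is $(-1)^j\deg_L(Z)$.

\begin{prop}\label{p.gram}
Let $Z_1,\dots,Z_m\subseteq Y$ be pairwise disjoint smooth connected
subvarieties of dimension $j$. For all sufficiently large $d$, we have
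\[\det\bigl(\nu_{Z_a}(d)\delta_{ab}-d^{-1}\beta(Z_a,Z_b)\bigr)_{1\le a,b\le m}\in \cG.\]
\end{prop}

\begin{proof}
We apply Lemma \ref{l.pencil} to $Z=\coprod Z_a$ and to the empty subscheme.
Let $i\colon D\to Y$ be as in part (1), and let $\alpha_a$ be the orthogonal
projection of the class of $Z_a$ to $V_\ell(D)$. Write
$[Z_a]=i^*y_a+\alpha_a$. Applying $i_*$, we get $y_a=d^{-1}L^{-1}[Z_a]$. The
self-intersection number of $Z_a$ in $D$ is $\int
c_j(N_{Z_a/D})=\nu_{Z_a}(d)$. Hence the matrix in the statement is the Gram
matrix of $\alpha_1,\dots,\alpha_m$.

The strict transform $\tilde D\subseteq \tilde Y$ is the blowup $\pi\colon
\tilde D\to D$ along $Z$, and is a smooth member of $\lvert dL-E\rvert$. It
meets $E$ transversally along a projective subbundle $E_D$. The restriction
$H^*(E)\to H^*(E_D)$ is surjective. Thus the image of $H^{2j}(\tilde Y)$ in
$H^{2j}(\tilde D)$ is the sum of $\pi^*i^*H^{2j}(Y)$ and the Gysin image of
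$H^{2j-2}(E_D)$. A class is orthogonal to this Gysin image if and only if it
restricts to zero on $E_D$. By the exact sequence
\[0\to H^{2j}(D)\to H^{2j}(\tilde D)\oplus H^{2j}(Z)\to H^{2j}(E_D),\]
this means that it has the form $\pi^*y$ with $y|_Z=0$, that is, with $y$
orthogonal to each $[Z_a]$. Therefore $\pi^*$ identifies the orthogonal
complement of $\alpha_1,\dots,\alpha_m$ in $V_\ell(D)$ isometrically with
$V_\ell(\tilde D)$.

By the blowup formula,
\[b_{2j}(\tilde Y)=b_{2j}(Y)+\sum_{s=1}^{j}b_{2j-2s}(Z),\qquad
b_{2j}(\tilde D)=b_{2j}(D)+\sum_{s=1}^{j-1}b_{2j-2s}(Z),\]
so that $\dim V_\ell(\tilde D)=\dim V_\ell(D)-m$. Hence the $\alpha_a$ are
linearly independent. As $V_\ell(\tilde D)$ is nondegenerate, their Gram
determinant is nonzero and equals $\disc\,V_\ell(D)/\disc\,V_\ell(\tilde D)$
modulo squares. We conclude by Proposition \ref{p.disc} for $Y$ and for
$\tilde Y$.
\end{proof}

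To apply this to arbitrary cycles, we use Kleiman's method of smoothing
cycles by degeneracy loci \cite{Kleiman}. We call a vector bundle $\cE$ on
$Y$ \emph{positive} if it has rank greater than $j$ and $\cE\otimes L^{-1}$ is
globally generated.

\begin{lemma}\label{l.smooth}
Let $\cE$ be a positive vector bundle. For every $m\ge 1$, there exist $m$
pairwise disjoint smooth connected subvarieties $Z\subseteq Y$ of class
$c_{j+1}(\cE)$. They have the same polynomial $\nu_Z$, which depends only on
the rank of $\cE$ and on the numerical equivalence classes of its Chern
classes.
\end{lemma}

\begin{proof}
Let $\rho$ be the rank of $\cE$ and let $e=\rho-j$. Let $Z$ be the locus where
a general map $\cO_Y^e\to \cE$ fails to be injective. The non-injective
$\rho\times e$ matrices have codimension $j+1$, and those of corank at least
two have codimension $2(j+2)>\dim Y$. Thus $Z$ has class $c_{j+1}(\cE)$, the
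corank along $Z$ is one, and $Z$ is disjoint from any subvariety of dimension
$j$ given in advance.

The map defines a general section of $\cE'=\cE\boxtimes \cO(1)$ on
$W=Y\times\bP^{e-1}$. Its zero scheme $Z'$ projects isomorphically onto $Z$.
The line bundle $\cO(1)$ on $\bP(\cE')$ is very ample, so the hyperplane
section $H$ defined by the section is smooth. This is equivalent to $Z'$
being smooth of codimension $\rho$, that is, of dimension $j$. Following
Sommese \cite{Sommese}, we note that $\bP(\cE')-H$ is affine and is a bundle
of affine spaces of dimension $\rho-1$ over $W-Z'$. Artin's vanishing theorem
and duality give $H^s_c(W-Z')=0$ for $s\le j$. Hence $Z'$ is nonempty and
connected.

Finally, $N_{Z/Y}=\cE'-T_{\bP^{e-1}}$ in $K_0(Z')$, so that
\[\nu_Z(d)=\int_W\frac{c_\rho(\cE')\,c(\cE')}{c(T_{\bP^{e-1}})(1+dL)}.\qedhere\]
\end{proof}

The following elementary lemma is where different primes interact.

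\begin{lemma}\label{l.arith}
Let $r,r'\in \prod_{\ell\neq p}\Q_\ell$. Let $\Xi\subseteq \Q$ be a subset
that is dense in $\Q_\ell$ for each $\ell\neq p$, such that $1-xr$ and
$1-xr'$ belong to $\cG$ for all $x\in \Xi$. If $r_\ell=r'_\ell$ for all
$\ell$ in a set $\Sigma$ of positive upper density, then $r=r'$.
\end{lemma}

\begin{proof}
Let $A_\Sigma\subseteq \Q^\times/\Q^{\times 2}$ be the group of classes that
are squares in $\Q_\ell$ for all $\ell\in \Sigma$. If $A_\Sigma$ has a
subgroup of order $2^s$, then the primes in $\Sigma$ split completely in a
number field of degree $2^s$, so that $\Sigma$ has upper density at most
$2^{-s}$. Thus $A_\Sigma$ is finite. Let $S$ be the finite set of primes at
which some element of $A_\Sigma$ has odd valuation.

For $x\in \Xi$, the element $u(x)=(1-xr)/(1-xr')$ belongs to $\cG$ and equals
$1$ at the primes in $\Sigma$. It is therefore represented by an element of
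$A_\Sigma$, and has even valuation at every $\ell\notin S$. On the other hand,
if $r_\ell\neq r'_\ell$, then $x\mapsto u(x)_\ell$ is a nonconstant fractional
linear function on $\Q_\ell$. It has odd valuation on a nonempty open set,
which meets $\Xi$. Thus $r_\ell=r'_\ell$ for all $\ell\notin S$.

We may now replace $\Sigma$ by the set of all primes outside $S\cup\{p\}$.
The new group $A_\Sigma$ is trivial and the new set $S$ is empty.
\end{proof}

\begin{prop}\label{p.beta}
Let $z$ and $z'$ be cycles of dimension $j$ on $Y$. If the class of $z$
vanishes for all $\ell$ in a set $\Sigma$ of positive upper density, then
$\beta(z,z')=0$.
\end{prop}

\begin{proof}
For a positive vector bundle $\cE$, put
$r(\cE)=\beta(c_{j+1}(\cE),c_{j+1}(\cE))$. Let $\cE_1$ and $\cE_2$ be positive
bundles whose Chern characters have the same $\ell$-adic class for all
$\ell\in\Sigma$. We claim that $r(\cE_1)=r(\cE_2)$.

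The two bundles have the same rank and numerically equivalent Chern classes,
so Lemma \ref{l.smooth} attaches to them the same polynomial $\nu$. Apply
Proposition \ref{p.gram} to $m$ disjoint subvarieties of class
$c_{j+1}(\cE_i)$. The determinant is $\nu(d)^m(1-x\,r(\cE_i))$, where
\[x=\frac{m}{d\,\nu(d)}.\]
Hence for each $m\ge 1$ there is $d_0(m)$ such that for $d\ge d_0(m)$, we have
$\nu(d)\neq 0$ and $1-x\,r(\cE_i)\in \cG$ for $i=1,2$. The set $\Xi$ of the
numbers $x$ so obtained is dense in each $\Q_\ell$. Indeed, given $x_0\in
\Q_\ell$, choose a power $d_1$ of $\ell$ such that $\nu(d_1)\neq 0$ and
$d_1\nu(d_1)x_0\in \Z_\ell$. Choose $m\ge 1$ close to $d_1\nu(d_1)x_0$, and
then take $d=d_1+\ell^t$ with $t$ large. Since $r(\cE_1)$ and $r(\cE_2)$ agree
on $\Sigma$, the claim follows from Lemma \ref{l.arith}.

The Chern character is an isomorphism $K_0(Y)_\Q\simeq \mathrm{CH}^*(Y)_\Q$.
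Up to multiplying $z$ and $z'$ by an integer, there are therefore
$\xi,\xi'\in K_0(Y)$ with $\ch(\xi)=z$ and $\ch(\xi')=z'$. Write
$\xi=[A]-[B]$ and $\xi'=[A']-[B']$ with vector bundles $A,B,A',B'$, and let
$\cF=B\oplus B'\oplus \cO_Y^{j+1}$. For $a,b\in\{0,1\}$ and $t$ large,
$(\cF+a\xi+b\xi')\otimes L^t$ is the class of a positive bundle $\cE_{ab}$. We
have
\[c_{j+1}(\cE_{ab})=w+\kappa(az+bz'),\qquad w=c_{j+1}(\cF\otimes L^t),\quad
\kappa=(-1)^jj!.\]
As $\ch(\cE_{1b})-\ch(\cE_{0b})=z\,e^{tL}$, the claim gives
$r(\cE_{1b})=r(\cE_{0b})$ for $b=0,1$. Therefore
\[2\kappa^2\beta(z,z')=r(\cE_{11})-r(\cE_{01})-r(\cE_{10})+r(\cE_{00})=0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.key}]
We have $\langle z,\pr_{Y*}(a\cup *b)\rangle=\langle \pr_Y^*z\cup
a,*b\rangle$, and $\pr_Y^*z\cup a$ satisfies the same hypothesis as $z$.
Changing notation, it suffices to show $\langle z,*b\rangle=0$, where $Y$ is
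connected of dimension $n$, the class $L$ is very ample, and $b$ is an
algebraic class of the same degree as $z$.

If this degree is at most $n$, then $*b$ is algebraic and we are done, since
$z$ is numerically trivial. Assume that the degree is $n+s$ with $s\ge 1$, and
put $y=*b$, so that $L^sy=b$. The variety $Y\times \bP^{s-1}$ has dimension
$n+s-1=2j+1$, and the pullbacks of $z$ and $b$ are cycles of dimension $j$ on
it. If $j=0$, then $z$ is a divisor of degree zero on a curve and its class
vanishes for all $\ell$. Assume $j\ge 1$, and let $h$ be the hyperplane class
of $\bP^{s-1}$. Since $h^s=0$, we have
\[(L+h)\sum_{t=0}^{s-1}(-h)^tL^{s-1-t}y=b.\]
Thus, on $Y\times \bP^{s-1}$ polarized by $L+h$, we have
$\beta(z,b)_\ell=(-1)^{s-1}\langle z,y\rangle$. This vanishes by Proposition
\ref{p.beta}.
\end{proof}

\section{Ranks and traces}\label{s.3}

Let $\cM$ be the category of pure motives over $k$ with rational
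coefficients, where a cycle is declared to be zero if its $\ell$-adic class
vanishes for all $\ell\neq p$. By Katz and Messing \cite{KM}, the K\"unneth
projectors are polynomials in a Frobenius endomorphism, with rational
coefficients independent of $\ell$. Thus the objects of $\cM$ are graded. We
modify the commutativity constraint by the usual signs, so that the
realization $M\mapsto M_\ell$ is a tensor functor to ordinary vector spaces
and commutes with exterior powers. The characteristic polynomial of an
endomorphism in $\cM$ lies in $\Q[T]$ and is independent of $\ell$.

We also allow coefficients in a number field $F$. A morphism $f\colon M\to
M'$ with coefficients in $F$ has a realization $f_\iota\colon M_\ell\otimes
\Qlb\to M'_\ell\otimes \Qlb$ for each embedding $\iota\colon F\to \Qlb$. We
say that a linear map between such realizations is \emph{motivated} if it is
a $\Qlb$-linear combination of maps induced by motivated correspondences.

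\begin{prop}\label{p.rank}
Let $f_1,\dots,f_n$ be morphisms of $\cM$ with coefficients in $F$, and let
$\iota_0\colon F\to \overline{\Q_{\ell_0}}$ be an embedding. Assume that for
each $i$ there is a motivated map $g_i$ such that
$f_{i,\iota_0}\,g_i\,f_{i,\iota_0}=f_{i,\iota_0}$. Then, for all $\ell$ in a
set of density one, there exists $\iota\colon F\to \Qlb$ such that
\[\rk(f_{i,\iota})\ge \rk(f_{i,\iota_0})\quad\text{for all $i$.}\]
\end{prop}

\begin{proof}
Put $\rho_i=\rk(f_{i,\iota_0})$, $f=\bigotimes_i\bigwedge^{\rho_i}f_i$, and
$g=\bigotimes_i\bigwedge^{\rho_i}g_i$. Then $g$ is motivated. Since
$g_if_{i,\iota_0}$ is an idempotent of rank $\rho_i$, we have
$\tr(gf_{\iota_0})=1$.

Let $\Sigma$ be the set of primes for which the conclusion fails. For
$\ell\in\Sigma$, we have $f_\iota=0$ for every $\iota\colon F\to\Qlb$. Write
$f=\sum_s\omega_sf^{(s)}$, where $(\omega_s)$ is a basis of $F$ over $\Q$ and
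the $f^{(s)}$ have rational coefficients. The matrix
$(\iota(\omega_s))_{\iota,s}$ is invertible, so $f^{(s)}_\ell=0$ for all $s$
and all $\ell\in \Sigma$. Now $\tr(gf^{(s)}_{\ell_0})$ is a linear combination
of intersection numbers of motivated classes with cycles representing the
graded components of $f^{(s)}$. If $\Sigma$ had positive upper density, these
would all vanish by Theorem \ref{t.key}, contradicting $\tr(gf_{\iota_0})=1$.
\end{proof}

\begin{defn}\label{d.sys}
Let $M$ and $M'$ be objects of $\cM$. A \emph{motivated system} from $M$ to
$M'$ is a family of linear maps $u_\ell\colon M_\ell\to M'_\ell$ of the form
\[u_\ell=A_\ell W_\ell^{-1}B_\ell,\]
where $A$, $W$, $B$ are morphisms of $\cM$ and each $W_\ell$ is bijective with
motivated inverse. Motivated systems $(u_\iota)_\iota$ with coefficients in
$F$ are defined in the same way.
\end{defn}

Morphisms of $\cM$ and inverses of Lefschetz isomorphisms are motivated
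systems. Motivated systems are stable under linear combinations and tensor
products, by taking direct sums and tensor products of the $W$'s. They are
also stable under composition, by the usual linearization of rational
expressions:
\[A_1W_1^{-1}B_1A_2W_2^{-1}B_2=
\begin{pmatrix}A_1&0\end{pmatrix}
\begin{pmatrix}W_1&-B_1A_2\\0&W_2\end{pmatrix}^{-1}
\begin{pmatrix}0\\B_2\end{pmatrix}.\]

\begin{theorem}\label{t.trace}
Let $\phi$ be an endomorphism of an object $M$ of $\cM$ and let $(u_\ell)$ be
a motivated system from $M$ to $M$ such that $u_\ell$ commutes with
$\phi_\ell$ for all $\ell$. Assume that the characteristic polynomial of
$u_\ell$ lies in $\Q[T]$ and is independent of $\ell$. Then
$\tr(u_\ell\phi_\ell)$ is a rational number independent of $\ell\neq p$.
\end{theorem}

\begin{proof}
Let $F$ be a number field splitting the characteristic polynomials of $\phi$
and $u$, with roots denoted by $\alpha$ and $\gamma$, respectively. The
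projector $e_{\alpha\gamma}$ onto the joint generalized eigenspace is a
polynomial in $\phi$ and $u$ with coefficients in $F$. It is thus a motivated
system, say $e_{\alpha\gamma}=AW^{-1}B$. Let $n_\iota(\alpha,\gamma)$ be the
rank of $e_{\alpha\gamma,\iota}$. We have
\begin{equation}\label{e.sum}
\tr(u_\ell\phi_\ell)=\iota\Bigl(\sum_{\alpha,\gamma}n_\iota(\alpha,\gamma)\,\alpha\gamma\Bigr),
\qquad \sum_{\alpha,\gamma}n_\iota(\alpha,\gamma)=\dim M_\ell,
\end{equation}
and $\dim M_\ell$ is independent of $\ell$.

Consider the morphism
$f_{\alpha\gamma}=\left(\begin{smallmatrix}W&B\\A&0\end{smallmatrix}\right)$
of $\cM$ with coefficients in $F$. In every realization,
\[\begin{pmatrix}1&0\\-AW^{-1}&1\end{pmatrix}
f_{\alpha\gamma}
\begin{pmatrix}1&-W^{-1}B\\0&1\end{pmatrix}
=\begin{pmatrix}W&0\\0&-e_{\alpha\gamma}\end{pmatrix}.\]
Thus $\rk(f_{\alpha\gamma,\iota})=\rk(W_\iota)+n_\iota(\alpha,\gamma)$, where
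$\rk(W_\iota)$ is the dimension of the source of $W$ and does not depend on
$\iota$. Moreover, the two triangular matrices and their inverses are
motivated, $W^{-1}$ is motivated, and $e_{\alpha\gamma}$ is a motivated
idempotent. Hence the morphisms $f_{\alpha\gamma}$ satisfy the hypothesis of
Proposition \ref{p.rank} at every embedding $\iota_0\colon F\to
\overline{\Q_{\ell_0}}$.

Fix $\ell_0$ and $\iota_0$, and put $x=\sum
n_{\iota_0}(\alpha,\gamma)\alpha\gamma\in F$. For $\ell$ in a set of density
one, the proposition provides $\iota\colon F\to \Qlb$ with $n_\iota\ge
n_{\iota_0}$. By \eqref{e.sum} we get $n_\iota=n_{\iota_0}$, and then
$\iota(x)=\tr(u_\ell\phi_\ell)\in \Q_\ell$. The minimal polynomial of $x$ thus
has a root in $\Q_\ell$ for a set of primes of density one. A transitive
permutation group of degree greater than one contains an element without
fixed points, so Chebotarev's theorem implies $x\in\Q$.

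We have shown that $\tr(u_{\ell_0}\phi_{\ell_0})$ is rational and equals
$\tr(u_\ell\phi_\ell)$ for a set of $\ell$ of density one. As $\ell_0$ is
arbitrary and two sets of density one intersect, the theorem follows.
\end{proof}

\section{Reduction from characteristic zero}\label{s.4}

Let $K$ be a finite extension of $\Q_p$, with ring of integers $\cO_K$ and
residue field~$\F_q$, and let $k$ be the residue field of $\bar K$. For $Y$
smooth and projective over $\cO_K$, we identify $H^*(Y_{\bar K},\Q_\ell)$ with
$H^*(Y_k,\Q_\ell)$ for $\ell\neq p$. This identification is compatible with
products, with Poincar\'e duality, and with the specialization of cycles
\cite[Section 20.3]{Fulton}. The action of $\Fr$ is induced by an
endomorphism in $\cM$.

\begin{prop}\label{p.complex}
Let $C^0\xrightarrow{d_0} C^1\xrightarrow{d_1} C^2$ be a complex in which each
$C^a$ is a finite direct sum of groups $H^w(Y_{\bar K},\Q_\ell)$, with $w$
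fixed and $Y$ smooth and projective over $\cO_K$. Assume that $d_0$ and $d_1$
are induced by algebraic correspondences over $K$, with rational coefficients
and independent of $\ell$. Then $\det(1-T\Fr,\Ker(d_1)/\Img(d_0))$ belongs to
$\Z[T]$ and is independent of $\ell\neq p$.
\end{prop}

\begin{proof}
Choose an embedding $\bar K\to\C$ and a relatively ample line bundle $L$ on
each $Y$, which we may assume to be of pure relative dimension $n$. The Betti
realization $C^\bullet_{\mathrm B}$ is a complex of rational Hodge structures
of weight $w$. By the Hodge--Riemann relations, $H^w(Y(\C),\Q)$ is polarized
by a form $\langle x,*_Hy\rangle$, where $*_H\colon H^w\to H^{2n-w}$ differs
from the Lefschetz involution by a sign on each component of the primitive
decomposition. The projectors of that decomposition are built from $L$ and
the inverses of the Lefschetz isomorphisms: for $a\le n$, the projector of
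$H^a$ onto $LH^{a-2}$ is $L\circ(L^{n-a+2})^{-1}\circ L^{n-a+1}$. Hence the
same is true of $*_H$ and its inverse.

Let $d_a^\dagger$ be the adjoint of $d_a$ for these polarizations. Up to
sign, it is $*_H^{-1}\circ{}^td_a\circ *_H$. Since $d_a$ is a morphism of Hodge
structures, $d_a^\dagger$ is also its adjoint for the associated positive
definite Hermitian forms. Therefore $\Delta=d_0d_0^\dagger+d_1^\dagger d_1$ is
a semisimple endomorphism of $C^1_{\mathrm B}$, and $\Ker(\Delta)$ maps
isomorphically onto $\Ker(d_1)/\Img(d_0)$. Let $P\in\Q[T]$ be such that
$u=P(\Delta)$ is the projector onto $\Ker(\Delta)$.

The formula defining $u$ makes sense in $\ell$-adic cohomology, where it gives
$u_\ell=u\otimes \Q_\ell$. On the special fiber, it shows that $(u_\ell)$ is a
motivated system. This system commutes with $\Fr$, because the
correspondences and the line bundles are defined over $K$. Its characteristic
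polynomial is that of $u$. Theorem \ref{t.trace}, applied to $\phi=\Fr^m$ for
all $m\ge 1$, shows that the characteristic polynomial of $\Fr$ on
$\Img(u_\ell)\simeq\Ker(d_1)/\Img(d_0)$ is rational and independent of $\ell$.
Its roots are eigenvalues of $\Fr$ on $C^1$, hence algebraic integers.
\end{proof}

\begin{cor}\label{c.lift}
Let $Y$ be smooth and projective over $\cO_K$, let $D\subseteq Y$ be a
relative strict normal crossing divisor, and let $X$ be the special fiber of
$Y-D$. Then for every $i$, the polynomial \eqref{e.P} belongs to $\Z[T]$ and
is independent of $\ell\neq p$.
\end{cor}

\begin{proof}
Let $D^{(a)}$ be the disjoint union of the $a$-fold intersections of
components of $D$, with $D^{(0)}=Y$. The spectral sequence
$E_1^{a,w}=H^w(D^{(a)}_k,\Q_\ell)\Rightarrow H^{a+w}_c(X_k,\Q_\ell)$ degenerates
at $E_2$ for reasons of weight. Its first differential is an alternating sum
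of restriction maps, so Proposition \ref{p.complex} applies to each
$E_2^{a,w}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
We may assume $B$ reduced. If $B_\Q$ is empty, then $B[1/N]$ is empty for some
$N$. By Noetherian induction, it thus suffices to prove the statement over
some nonempty open subscheme of $B$ when $B_\Q$ is nonempty. So we may assume
that $B$ is integral and smooth over $\Z$, with generic point $\eta$, and we
may shrink $B$.

Let $\delta$ be a bound for the dimensions of the fibers of $f$. Choose a
compactification $\bar X_\eta$ of $X_\eta$, with boundary $Z_\eta$. By Chow's
lemma and resolution of singularities, there are proper hypercoverings
$Y_{\bullet,\eta}\to \bar X_\eta$ and $Z_{\bullet,\eta}\to Z_\eta$ by smooth
projective schemes, together with a morphism $Z_{\bullet,\eta}\to
Y_{\bullet,\eta}$ lifting the inclusion \cite[Section 6.2]{HodgeIII}. We keep
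only the terms of index at most $2\delta+2$. After shrinking $B$, all these
data extend over $B$ in such a way that $\bar X$ is proper over $B$, $X=\bar
X-Z$, the schemes $Y_a$ and $Z_a$ are smooth and projective over $B$, and the
maps to the coskeleta are surjective. We complete $Y_\bullet$ and $Z_\bullet$
by coskeleta. They are proper hypercoverings and remain so after any base
change. Cohomological descent gives, for each geometric point $\bar b$ of
$B[1/\ell]$, a spectral sequence
\begin{equation}\label{e.ss}
E_1^{a,w}=H^w(Y_{a,\bar b},\Q_\ell)\oplus H^w(Z_{a-1,\bar b},\Q_\ell)
\Rightarrow H^{a+w}_c(X_{\bar b},\Q_\ell),
\end{equation}
whose first differential is a signed sum of pullback maps.

Let $b\in B(\F_q)$. For $a\le 2\delta+2$, the term $E_1^{a,w}$ is pure of
weight $w$. Hence $E_2^{a,w}=E_\infty^{a,w}$ for $a+w\le 2\delta$. As $B$ is
smooth over $\Z$, the point $b$ lifts to the ring of Witt vectors $W(\F_q)$.
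Pulling back $Y_\bullet$ and $Z_\bullet$ along such a lift, we see that
Proposition \ref{p.complex} applies to each $E_2^{a,w}$ with $a+w\le 2\delta$.
This proves the statement for $i\le 2\delta$. For $i>2\delta$, we have
$R^if_!\Q_\ell=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.deg}]
Each of $Y$ and $Z$ is defined by $\binom{n+d}{d}$ forms of degree $d$,
possibly zero. Apply Theorem \ref{t.main} to the universal family over the
affine space of their coefficients.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.local}]
By Noetherian induction, we may assume that $B$ is as in the proof of Theorem
\ref{t.main}. The spectral sequence \eqref{e.ss} is the stalk of a spectral
sequence of sheaves on $B[1/\ell]$. In total degree at most $2\delta$, its
$E_2$ terms are lisse, and its higher differentials vanish because they do at
closed points. Thus $\cF_\ell=R^if_!\Q_\ell$ is lisse on $B[1/\ell]$. Shrinking
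$B$ and enlarging $N$, we may assume by resolution of singularities over $\Q$
that $B$ is the complement of a relative strict normal crossing divisor in a
smooth projective $\Z[1/N]$-scheme $\bar B$.

The point $b\in B(K)$ extends to $\Spec(\cO_K)\to \bar B$. Let $x\in \bar
B_{\F_p}$ be the image of the closed point. Let $B_{(x)}$ be the inverse image
of $B$ in the Henselization of $\bar B$ at $x$, and let $B_{(x),p}$ be its
reduction modulo $p$. Then $b$ factors through $B_{(x)}$, and $\sigma$ maps to
an element $\sigma'$ of $\pi_1(B_{(x)})$ lying over an integral power of the
Frobenius of $x$.

The generic points of the boundary have characteristic zero, so every finite
\'etale cover of $B_{(x)}$ is tamely ramified. By Abhyankar's lemma \cite[XIII
5.2, 5.3]{SGA1}, $\pi_1(B_{(x)})$ is an extension of $\Gal(\bar x/x)$ by
$\prod_{\ell\neq p}\Z_\ell(1)^r$, where $r$ is the number of boundary
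components through $x$, and it is identified with the tame fundamental group
of $B_{(x),p}$. In particular, $\sigma'$ comes from an element of the Weil
group of $B_{(x),p}$, and the restrictions of the $\cF_\ell$ to $B_{\F_p}$ are
tamely ramified along the boundary. These restrictions are compatible by
Theorem \ref{t.main}.

Now \cite[Proposition 2.10 (2)]{LZ} states that a compatible system of lisse
sheaves, tamely ramified along a normal crossing divisor in a regular scheme,
has compatible traces on the Weil groups of the punctured Henselizations at
closed points. Applied to $B_{\F_p}\subseteq \bar B_{\F_p}$, it shows that the
trace of $\sigma'$ on $\cF_\ell$ is rational and independent of $\ell\neq p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.mot}]
Since $G$ is reductive, the algebra $\Q[G]^G$ is finitely generated, and it is
spanned by the functions $g\mapsto\tr(ug,V)$, where $V$ is a representation of
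$G$ over $\Q$ and $u$ is an endomorphism of $V$ commuting with $G$. It is thus
enough to show, for one pair $(V,u)$, that for almost all $v$ the number
$\tr(u\rho_\ell(\Fr_v),V\otimes \Q_\ell)$ is defined, rational, and independent
of the prime $\ell$ not divisible by $v$.

The representation $V$ is the Betti realization of a direct summand of a
finite sum $H$ of motives $h(Y)(r)$, with $Y$ smooth and projective over $E$.
We extend $u$ by zero to an endomorphism of $H$. It is a matrix of motivated
correspondences, and its $\ell$-adic realizations $u_\ell$ commute with
$\Gal(\bar E/E)$. Each entry is a rational linear combination of classes
$\pr_*(a\cup *b)$, where the algebraic cycles $a$, $b$ and the polarized
auxiliary varieties are the same for the Betti and for all $\ell$-adic
realizations \cite[Section 2]{Andre}.

Exclude the finitely many places $v$ at which one of the varieties $Y$ or one
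of the polarized auxiliary varieties has bad reduction. For any other $v$, the
representation $H_\ell$ is unramified at $v$, and on the special fiber $u_\ell$
is given by the same formula with $a$ and $b$ replaced by their
specializations. This formula is built from algebraic correspondences and
inverses of Lefschetz isomorphisms by sums, tensor products, and composition.
Hence $(u_\ell)$ is a motivated system. It commutes with $\Fr_v$, and its
characteristic polynomial is that of the Betti realization of $u$. The
assertion follows from Theorem \ref{t.trace}. Taking $V$ faithful shows that
$\rho_\ell$ is unramified at almost all $v$, uniformly in $\ell$ prime to $v$.
\end{proof}

\end{document}
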